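# The two-weight problem for the Bergman projection, and for smooth singular integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the pairs of measures for which the Bergman projection of the disc satisfies a two-weight $L^2$ inequality. A Berezin condition and testing on Carleson boxes are necessary and sufficient. The proof rests on a two-weight theorem for all sufficiently smooth Calderón–Zygmund kernels and arbitrary Radon measures, with no energy, doubling or support hypothesis. That theorem also gives two-weight $T1$ theorems for the Cauchy and Beurling transforms, and a characterization for the Riesz transforms in every dimension.

## 1. Results

### 1.1. The Bergman projection

Fix $d>1$. For a finite positive Borel measure $\sigma$ on the unit disc $\mathbb D$, put
$$P_\sigma f(z)=\int_{\mathbb D}\frac{f(w)}{(1-z\bar w)^d}\,d\sigma(w).$$
The two-weight problem asks when $P_\sigma:L^2(\sigma)\to L^2(\omega)$ is bounded. For $d=2$, $d\sigma=v^{-1}dA$ and $d\omega=u\,dA$, this is boundedness of the Bergman projection from $L^2(v)$ to $L^2(u)$.

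Békollé and Bonami [BB] solved the one-weight case. Aleman, Pott and Reguera [APR] solved the two-weight problem for the positive kernel $|1-z\bar w|^{-2}$, and for the projection itself when the weights are squared moduli of analytic functions. They also showed that the Berezin condition below is not sufficient. Fang and Wang [FW] gave a characterization under doubling-type hypotheses. Brocchi [Br] gave sufficient conditions and records the general problem as open.

For a half-open interval $I$ with $|I|\le2\pi$, let
$$C_I=\{re^{i\varphi}:\varphi\in I,\ 1-|I|/2\pi\le r<1\}.$$
Let $\mathfrak T_{\rm box}$ be the least constant such that, for all $I$,
$$\int_{C_I}|P_\sigma 1_{C_I}|^2d\omega\le \mathfrak T_{\rm box}^2\,\sigma(C_I),\qquad \int_{C_I}|P_\omega 1_{C_I}|^2d\sigma\le \mathfrak T_{\rm box}^2\,\omega(C_I).$$
The Berezin constant is defined by
$$\mathcal B^2=\sup_{\lambda\in\mathbb D}\,(1-|\lambda|^2)^{2d}\int\frac{d\sigma(w)}{|1-\bar\lambda w|^{2d}}\int\frac{d\omega(z)}{|1-\bar\lambda z|^{2d}}.$$

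**Theorem A.** *For all finite positive Borel measures $\sigma,\omega$ on $\mathbb D$,*
$$\|P_\sigma\|_{L^2(\sigma)\to L^2(\omega)}\approx\mathcal B+\mathfrak T_{\rm box},$$
*with constants depending only on $d$.*

### 1.2. Singular integrals

Let $\omega$ and $\sigma$ be Radon measures on closed sets $X,Y\subset\mathbb R^n$ respectively. Common atoms are allowed. Fix $0<d<\kappa$ and $0<\delta\le1$. Fix also finite-dimensional spaces $V,V'$ of complex polynomials, each containing the constants.

A Borel kernel $K$ on $X\times Y$, defined off the diagonal, is *admissible* if the following holds. For distinct $z\in X$ and $y\in Y$ there is $p_{z,y}\in V'$ such that, for all $x\in X$ with $|x-z|\le|z-y|/2$,
$$|K(z,y)|\le \frac{C}{|z-y|^{d}},\qquad |K(x,y)-K(z,y)|\le \frac{C|x-z|^\delta}{|z-y|^{d+\delta}},\tag{K1}$$
$$|K(x,y)-p_{z,y}(x)|\le \frac{C|x-z|^\kappa}{|z-y|^{d+\kappa}}.\tag{K2}$$
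The adjoint kernel $K^*(y,x)=\overline{K(x,y)}$ must satisfy the same conditions, with $(X,V')$ and $(Y,V)$ exchanged.

By Taylor's theorem, a kernel with the standard derivative bounds up to order $\lfloor d\rfloor+1$ is admissible, with $V=V'$ the polynomials of degree at most $\lfloor d\rfloor$. For a holomorphic kernel in the plane we may take holomorphic polynomials for $V'$ and their conjugates for $V$.

Let $\psi$ equal $1$ on $[0,1]$, equal $2-t$ on $[1,2]$, and vanish beyond. For $0<a<b$ put
$$K_{a,b}(x,y)=K(x,y)\Big[\psi\Big(\frac{|x-y|}b\Big)-\psi\Big(\frac{|x-y|}a\Big)\Big],\qquad Tf=T_{a,b}f=\int K_{a,b}(\cdot,y)f(y)\,d\sigma(y).$$
The kernels $K_{a,b}$ satisfy (K1) uniformly. We write $\|T\|$ for the norm from $L^2(\sigma)$ to $L^2(\omega)$. Norms of functions are taken in whichever of these spaces applies. Cubes are half-open and axis-parallel, and balls are open.

We use two Muckenhoupt constants. The first is
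$$A^2=\sup\frac{\sigma(B)\,\omega(B')}{\operatorname{dist}(B,B')^{2d}},$$
taken over balls of equal radius $t$ at distance at least $t$. The second is
$$\mathcal A^2=\sup_{B=B(c,t)}\Big[\omega(B)\int_{(2B)^c}\frac{d\sigma(y)}{|y-c|^{2d}}+\sigma(B)\int_{(2B)^c}\frac{d\omega(x)}{|x-c|^{2d}}\Big].$$
Clearly $A\lesssim\mathcal A$. Let $\mathfrak T_{\rm pol}$ be the least constant such that, for all cubes $Q$, all $p\in V$ and all $q\in V'$,
$$\|1_QT(p1_Q)\|\le\mathfrak T_{\rm pol}\|p1_Q\|,\qquad \|1_QT^*(q1_Q)\|\le\mathfrak T_{\rm pol}\|q1_Q\|.$$
Let $\mathfrak T_1$ be the corresponding constant for $p=q=1$.

**Theorem B.** *For every admissible kernel, $\|T\|\lesssim A+\mathfrak T_{\rm pol}$.*

**Theorem C.** *Suppose that $n=1$, or that $n=2$ and each of $V,V'$ consists of holomorphic polynomials or of antiholomorphic polynomials. Then for every admissible kernel, $\|T\|\lesssim\mathcal A+\mathfrak T_1$.*

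The implied constants do not depend on $\sigma,\omega,a,b$. For a given truncation, (K1) and (K2) are used only when $|z-y|\le4b$.

The testing constants are at most $\|T\|$. If a scalar or vector kernel also satisfies $|K(x,y)|\gtrsim|x-y|^{-d}$, then $\mathcal A\lesssim\sup_{a,b}\|T_{a,b}\|$. To see this, cut $B=B(c,t)$ into boundedly many sets $E$ of small diameter. By (K1), $|\int_EK(x,y)\,d\sigma(y)|\gtrsim\sigma(E)|x-c|^{-d}$ off $2B$. Now test on $1_E$, and argue likewise for the adjoint.

Taking suprema over truncations, we obtain the following characterizations for **arbitrary** $\sigma$ and $\omega$.

* The Cauchy transform and the Beurling transform are each bounded if and only if $\mathcal A+\mathfrak T_1<\infty$.
* The Riesz transform with kernel $(x-y)/|x-y|^{d+1}$ on $\mathbb R^n$ is bounded if and only if $A+\mathfrak T_{\rm pol}<\infty$, with polynomials of degree at most $\lfloor d\rfloor$. For $d<1$ only indicators are tested.

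We do not decide whether indicators suffice for the remaining Riesz transforms.

A characterization for arbitrary measures was known for the Hilbert transform [LSSU, La, Hy]. Results in higher dimensions needed additional hypotheses, such as energy conditions [SSU2] or doubling [ASU]. Others required one measure to live on a line or circle [LSSUW], on a $C^{1,\delta}$ curve [SSU1], or, most recently, on a $C^{1,\mathrm{Dini}}$ curve [LSSW]. A polynomial testing theorem on the line, with an energy hypothesis, was conjectured in [RSW].

### 1.3. Method

Our main estimate resembles the end/side decomposition of Sawyer, Shen and Uriarte-Tuero [SSU1]. They split the part of $\sigma$ outside a cube in two. The end piece is controlled through testing. In the side piece, one factor of $\sigma$ is absorbed by the Muckenhoupt condition and the other is summed by packing. They also use one-dimensionality to reduce boundary interactions to Hardy's inequality at a point.

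Their treatment of the end piece uses energy reversal, which is unavailable here. We make a similar split along the chain of ancestors of a cube, cutting it where a density of $\sigma$ is largest. With enough vanishing moments on the $\omega$ side, both pieces then decay geometrically, and no reversal is needed. Hardy's inequality is also what takes us from polynomials to indicators, and from cubes to Carleson boxes.

We borrow several ideas:

* random grids, good cubes and removal of boundary strips, from [NTV];
* polynomial martingale differences, from [RSW];
* the smallness of Muckenhoupt ratios on non-doubling cubes, from [HLS, CL] ([HLS] suggests that this might help to avoid energy conditions);
* approximation of polynomials by step functions with an absorbed error, from [Sa].

We also use the matrix Carleson embedding theorem [CT].

## 2. Positive operators

For a bounded Borel set $E$ put $\omega^\circ(E)=\omega(E)-\max_{z\in E}\omega(\{z\})$. Removing a largest atom of $E$ shows that
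$$\sum_i\omega^\circ(E_i)\le\omega^\circ(E)\quad\text{for disjoint }E_i\subset E.\tag{1}$$
The norm of a kernel means the norm of its operator from $L^2(\sigma)$ to $L^2(\omega)$.

**Lemma 1.**

(a) *The kernel $1_{0<|x-y|\le t}$ has norm $\lesssim At^d$. The kernel $|x-y|^{-d-\delta}1_{|x-y|\ge t}$ has norm $\lesssim At^{-\delta}$.*

(b) *Every cube satisfies $\omega^\circ(Q)\sigma(Q)\lesssim A^2\ell(Q)^{2d}$.*

(c) *For $m\in\mathbb R^n$ and $c>0$, the kernel $|x-y|^{-d}1_{x\ne y,\ |x-y|\ge c|y-m|}$ has norm $\lesssim_c\mathcal A$.*

*Proof.* (a) Tile $\mathbb R^n$ by cubes of diameter $t/4$. The kernel $1_{t\le|x-y|<2t}$ connects each tile to boundedly many others, and each block has norm $\lesssim At^d$. So this kernel has norm $\lesssim At^d$. Sum over dyadic annuli.

(b) By (a), disjoint sets $E,E'\subset Q$ satisfy $\omega(E)\sigma(E')\lesssim A^2\ell(Q)^{2d}$. If an atom $z$ carries more than half of $\omega(Q)$, use
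$$\omega^\circ(Q)\sigma(Q)\le\omega(Q\setminus\{z\})\sigma(\{z\})+\omega(\{z\})\sigma(Q\setminus\{z\}).$$
Otherwise (a) gives
$$\tfrac12\omega(Q)\sigma(Q)\le\iint_{Q\times Q}1_{x\ne y}\,d\omega\, d\sigma\lesssim A\ell(Q)^d\big(\omega(Q)\sigma(Q)\big)^{1/2}.$$

(c) The kernel is $\lesssim_c(|x-m|+|y-m|)^{-d}1_{x\ne y}$. Where $|x-m|$ and $|y-m|$ are within a factor $4$, apply (a) on dyadic annuli about $m$ and use bounded overlap.

For the region $|x-m|>4|y-m|$, put $B_k=B(m,2^{k-1})$ and $w_k=2^{-2kd}\omega\{2^k\le|x-m|<2^{k+1}\}$. The weighted Hardy inequality [Mu] gives
$$\sum_kw_k\Big(\int_{B_k}|f|\,d\sigma\Big)^2\le4\sup_k\Big(\sigma(B_k)\sum_{l\ge k}w_l\Big)\|f\|^2\lesssim\mathcal A^2\|f\|^2.$$
The remaining region is dual to this one. ∎

From now on we assume $A<\infty$. By (a), every truncation then has finite norm, so small multiples of $\|T\|$ may be absorbed.

## 3. Grids and martingales

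Let $\beta_i$, $i\in\mathbb Z$, be independent and uniform in $\{1,2\}^n$. The partitions
$$\mathcal D_k=\Big\{4^{-k}([0,1)^n+m)+\sum_{i>k}4^{-i}\beta_i:\ m\in\mathbb Z^n\Big\}$$
are nested. Put $\mathcal D=\bigcup_k\mathcal D_k$. Write $I^{(u)}$ for the $u$-th ancestor of $I$, and $\partial_k$ for the union of the boundaries of the cubes of $\mathcal D_k$.

Let $\mathcal Q$ be the family of all cubes occurring in some such grid. **From now on $\mathfrak T_{\rm pol}$ is computed over $\mathcal Q$ only.** This strengthens Theorem B. Put $M=A+\mathfrak T_{\rm pol}$.

Each coordinate of the shift of $\mathcal D_k$ lies in $4^{-k}[1/3,2/3]$. Hence the ancestors of any cube exhaust $\mathbb R^n$, and:

**(G)** A coordinate hyperplane either cuts $Q\in\mathcal Q$ in its middle third or lies at distance at least $\ell(Q)/3$ from $Q$.

Each coordinate of $\sum_{i\ge1}4^{-i}\beta_i$ lies with probability $2^{-s}$ in each of $2^s$ distinct $4$-adic intervals of length $4^{-s}$. So for every fixed $x$,
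$$\mathbb P\{\operatorname{dist}(x,\partial_k)\le\varepsilon4^{-k}\}\lesssim\varepsilon^{1/2}.\tag{2}$$

Let $E_I$ be the orthogonal projection of $L^2(\sigma)$ onto $1_IV$. Define
$$E_k=\sum_{I\in\mathcal D_k}E_I,\qquad \Delta_I=\sum_{I'\text{ child of }I}E_{I'}-E_I,\qquad D_k=E_{k+1}-E_k.$$
The $\Delta_I$ are mutually orthogonal projections. Each annihilates $1_IV$, and $\Delta_If$ is supported in $I$ with mean zero. As $k\to\infty$, $E_k$ tends strongly to the identity. As $k\to-\infty$, it tends strongly to a projection $E_{-\infty}$.

We write $E_k^0,D_k^0$ when $V$ is replaced by the constants. We write $f_I$ for the $\sigma$-average of $f$ on $I$, taken to be zero if $\sigma(I)=0$. Primes denote the corresponding objects for $\omega$, $V'$ and an independent grid $\mathcal D'$.

Choose $\gamma\in(0,1/2)$ so small that
$$\tau:=\kappa-\gamma(d+\kappa)>d,\qquad\text{and put }\eta=(\tau-d)/2.$$
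Let $r$ be an integer with $2^r\ge10\sqrt n$. Call $J\in\mathcal D'_j$ *good* if
$$\operatorname{dist}(J,\partial_k)\ge\ell(J)^\gamma(4^{-k})^{1-\gamma}\quad\text{for all }k\le j-r.\tag{3}$$
Good cubes of $\mathcal D$ are defined symmetrically. By (2), conditionally on its own grid, a cube is bad with probability $\lesssim\sum_{s\ge r}4^{-\gamma s/2}\lesssim2^{-\gamma r}$.

For good $J\in\mathcal D'_j$ and $k\le j-r$, let $J_k\in\mathcal D_k$ be the cube containing $J$. Put $\hat J=J_{j-r}$. Then
$$\operatorname{dist}(J,J_k^c)\ge2^{j-k}\ell(J)\ge10\operatorname{diam}J.\tag{4}$$

**Lemma 2.** *Let $t\ge2\sqrt n\,4^{-j}$. For each $J\in\mathcal D'_j$, suppose that $|h_J|\le h$ and that $h_J$ vanishes at distance less than $t$ from $J$. Then*
$$\sum_{J\in\mathcal D'_j}\|\Delta'_JTh_J\|^2\lesssim A^2(4^{-j}/t)^{2\delta}\|h\|^2.$$

*Proof.* For $x,z\in J\cap X$, (K1) gives
$$|Th_J(x)-Th_J(z)|\lesssim4^{-j\delta}\int_{|x-y|\ge t}|x-y|^{-d-\delta}h(y)\,d\sigma(y).$$
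The projection $\Delta_J'$ annihilates constants. Fix $z$, integrate in $x$, sum over $J$, and use Lemma 1(a). ∎

## 4. The end/side estimate

For $I\in\mathcal D$ with $I\supsetneq\hat J$, let $I_J$ be the child of $I$ containing $J$. Define
$$\Phi_Jf=f_{\hat J}1_{\hat J}+\sum_{I\supsetneq\hat J}f_I1_{I\setminus I_J}.$$

**Proposition 3.** $\displaystyle\sum_{J\ \rm good}\|\Delta'_JT\Phi_Jf\|^2\lesssim M^2\|f\|^2$.

*Proof.* It suffices to let $J$ range over a finite family of good cubes. Choose $F\in\mathcal D$ containing every $\hat J$ and the $2b$-neighbourhood of every $J$. The values of $\Phi_Jf$ outside $F$ play no role. All cubes of $\mathcal D$ in this proof are contained in $F$.

**Step 1: removing the cutoff.** Let
$$Z_J=\{y\notin\hat J:\operatorname{dist}(y,J)\in[a/2,2a]\cup[b/2,2b]\}.$$
If $|h_J|\le h$ for all $J$, then
$$\sum_J\|\Delta_J'T(1_{Z_J}h_J)\|^2\lesssim A^2\|h\|^2.\tag{5}$$
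Indeed, by (4), the part of $Z_J$ at scale $a$ is empty unless $10\operatorname{diam}J\le2a$. For the remaining generations, apply Lemma 2 with $t=a/2$ and sum a geometric series. Scale $b$ is treated in the same way.

Put $T_Jh=\Delta'_JT(1_{Z_J^c}h)$. The function $|\Phi_Jf|$ is bounded by the martingale maximal function of $f$. By (5) and Doob's inequality, it suffices to estimate $\sum_J\|T_J\Phi_Jf\|^2$. Testing and (5) also give
$$\sum_{\hat J\subset Q}\|T_J1_Q\|^2\lesssim M^2\sigma(Q)\qquad(Q\in\mathcal D).\tag{6}$$

**Step 2: the size of the coefficients.** For $I\supsetneq\hat J$ put $v_I(J)=T_J1_{I\setminus I_J}$.

If $y\notin\hat J\cup Z_J$, then (4) shows that $K_{a,b}(\cdot,y)$ equals either $0$ or $K(\cdot,y)$ throughout $J\cap X$. Apply (K2) at a point $z\in J\cap X$ of largest $\omega$-mass. The error in (K2) vanishes at $z$, and $\Delta'_J$ annihilates $V'$. Therefore
$$\|\Delta'_JK_{a,b}(\cdot,y)\|\lesssim\omega^\circ(J)^{1/2}\ell(J)^\kappa\operatorname{dist}(y,J)^{-d-\kappa}.$$
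Integrating over $(I\setminus I_J)\setminus Z_J$ and using (3), we get
$$\|v_I(J)\|\lesssim\omega^\circ(J)^{1/2}\,\ell(J)^\tau\,\frac{\sigma(I)}{\ell(I)^{d+\tau}}.\tag{7}$$

**Step 3: ends and sides.** Put $q_I=\sigma(I)\ell(I)^{-2d-\eta}$. Call $S$ a *record* if $q_S>q_I$ whenever $S\subsetneq I\subset F$. In particular $F$ is a record. Let $S(I)$ be the smallest record containing $I$. It is the largest cube at which $q$ attains its maximum on the chain from $I$ to $F$. In particular $q_I\le q_{S(I)}$.

*End estimate.* If $S$ is a record, then $\sigma(S^{(u)})\le4^{(2d+\eta)u}\sigma(S)$. Sum the square of (7) over each generation using (1), and then over generations. With Lemma 1(b), this gives, for $u\ge1$,
$$\sum_{\hat J\subset S}\|v_{S^{(u)}}(J)\|^2\lesssim4^{-2\eta u}\,\frac{\omega^\circ(S)\sigma(S)^2}{\ell(S)^{2d}}\lesssim A^24^{-2\eta u}\sigma(S).\tag{8}$$

*Side estimate.* Suppose $S(I)=I^{(u)}=:S$, where $u\ge0$. Then $\sigma(I)\ell(I)^{-2d}\le4^{-\eta u}\sigma(S)\ell(S)^{-2d}$ and $\omega^\circ(I)\le\omega^\circ(S)$. So for $s\ge1$,
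$$\sum_{J:\ \hat J^{(s)}=I}\|v_I(J)\|^2\lesssim4^{-2\tau s}\,\frac{\omega^\circ(I)\sigma(I)}{\ell(I)^{2d}}\,\sigma(I)\lesssim A^24^{-2\tau s-\eta u}\sigma(I).\tag{9}$$

**Step 4: summation.** With $S=S(\hat J)$ we have the identity
$$T_J\Phi_Jf=f_ST_J1_F+\sum_{S\subsetneq I\subset F}(f_I-f_S)v_I(J)+\sum_{\hat J\subsetneq I\subset S}(f_I-f_S)v_I(J)+(f_{\hat J}-f_S)T_J1_{\hat J}.$$
We bound the $\ell^2$ norm in $J$ of each of the four terms by $CM\|f\|$. We use the orthogonality estimate
$$\sum_I\sigma(I)|f_I-f_{I^{(u)}}|^2\le\sum_k\|E^0_kf-E^0_{k-u}f\|^2\le u\|f\|^2.\tag{10}$$
We also use the Carleson embedding theorem: if $\mu_I\ge0$ and $\sum_{I\subset Q}\mu_I\le\sigma(Q)$ for all $Q$, then $\sum_I\mu_I|f_I|^2\le4\|f\|^2$.

*First term.* For any record $S\supset\hat J$ we have $T_J1_F=T_J1_S+\sum_{u\ge1}v_{S^{(u)}}(J)$. By (6) and (8),
$$\sum_{\hat J\subset S}\|T_J1_F\|^2\lesssim M^2\sigma(S).$$
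Put $\mu_S=\sum_{S(\hat J)=S}\|T_J1_F\|^2$. Applying the last bound to the maximal records inside a cube $Q$ gives $\sum_{S\subset Q}\mu_S\lesssim M^2\sigma(Q)$. Carleson embedding now applies.

*Second term.* By (8) and (10), the part with $I=S^{(u)}$ has $\ell^2$ norm $\lesssim A4^{-\eta u}\sqrt u\,\|f\|$. Sum over $u$.

*Third term.* Here $S(I)=S$. By (9) and (10), the part with $I=\hat J^{(s)}$ and $S=I^{(u)}$ has $\ell^2$ norm $\lesssim A4^{-\tau s-\eta u/2}\sqrt u\,\|f\|$. Sum over $s$ and $u$.

*Fourth term.* Fix a record $S$ and let $\mathcal C=\{I:S(I)=S\}$. If $I\in\mathcal C$, then every cube between $I$ and $S$ is in $\mathcal C$. For $Q,\hat J\in\mathcal C$ with $\hat J\subset Q$, write
$$T_J1_{\hat J}=T_J1_Q-\sum_{\hat J\subsetneq I\subset Q}v_I(J).$$
For fixed $u$, the cubes $I\subset Q$ with $I^{(u)}=S$ are disjoint. Hence (6), (9) and Minkowski's inequality in $(s,u)$ give
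$$\sum_{\hat J\in\mathcal C,\ \hat J\subset Q}\|T_J1_{\hat J}\|^2\lesssim M^2\sigma(Q).$$
This extends to every $Q$: if $Q\notin\mathcal C$, then either $Q\supset S$ or the sum is empty.

Let $f^S$ be the sum of the Haar martingale differences of $f$ over the cubes of $\mathcal C$. Its average on any $I\in\mathcal C$ of positive measure is $f_I-f_S$. Carleson embedding gives
$$\sum_{\hat J\in\mathcal C}|f_{\hat J}-f_S|^2\|T_J1_{\hat J}\|^2\lesssim M^2\|f^S\|^2.$$
Finally, $\sum_S\|f^S\|^2\le\|f\|^2$. ∎

## 5. Proof of Theorem B

Proposition 3 uses averages of $f$. We must now pass to its polynomial projections.

Culiuc and Treil [CT, Theorem 1.1] proved the following. Let $W$ be a positive semidefinite $N\times N$ matrix measure, and let $H_I\ge0$ be matrices with $\sum_{I\subset Q}W(I)H_IW(I)\le W(Q)$ for all $Q\in\mathcal D$. Then
$$\sum_I\Big|H_I^{1/2}\int_IdW\,\vec f\,\Big|^2\le C_N\|\vec f\|_{L^2(W)}^2.$$

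We need the following consequence. Let $\Lambda_I$ be nonnegative Hermitian forms on the subspaces $1_IV\subset L^2(\sigma)$. Then
$$\sum_{I\subset Q}\Lambda_I(p1_I)\le\|p1_Q\|^2\ \ (Q\in\mathcal D,\ p\in V)\quad\Longrightarrow\quad\sum_I\Lambda_I(E_If)\lesssim\|f\|^2.\tag{11}$$
To deduce this, write $V=\{\mathbf v^*\xi:\xi\in\mathbb C^N\}$ for a column $\mathbf v$ of polynomials, and write $\Lambda_I(1_I\mathbf v^*\xi)=\xi^*L_I\xi$. Take
$$dW=\mathbf v\mathbf v^*d\sigma,\qquad \vec f=f\mathbf v/|\mathbf v|^2,\qquad H_I=W(I)^+L_IW(I)^+,$$
where $+$ denotes the pseudoinverse. Since $\ker W(I)\subset\ker L_I$, we have $W(I)H_IW(I)=L_I$. Moreover $\|\vec f\|_{L^2(W)}=\|f\|$, and $E_If=1_I\mathbf v^*\xi$ with $W(I)\xi=\int_IdW\vec f$. This proves (11).

**Proposition 4.** $\displaystyle\sum_j\sum_{J\in\mathcal D'_j\ \rm good}\|\Delta'_JTE_{j-r}f\|^2\lesssim M^2\|f\|^2$.

*Proof.* For good $J\in\mathcal D_j'$ put
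$$R_J^0f=\sum_i1_{(J_{\min(i+1,\,j-r)})^c}\,D_i^0f,\qquad R_Jf=\sum_{i\ge j-r}1_{\hat J^c}\,D_if.$$
These series converge in $L^2(\sigma)$ on bounded sets, and both vanish on $\hat J$. On $J_k\setminus J_{k+1}$ we have $R^0_Jf=f-f_{J_k}$. Off $\hat J$ we have $R_Jf=f-E_{j-r}f$. Consequently
$$E_{j-r}f=(E_{\hat J}f-f_{\hat J}1_{\hat J})+\Phi_Jf+R_J^0f-R_Jf.\tag{12}$$

Let $h_{J,i}$ be the $i$-th summand of $R_J^0f$ or of $R_Jf$. Let $h_i$ be $D_i^0f$ or $D_if$ accordingly. We claim that
$$\Big(\sum_{J\in\mathcal D'_j\ \rm good}\|\Delta'_JTh_{J,i}\|^2\Big)^{1/2}\lesssim A2^{-\delta|i-j|}\|h_i\|.\tag{13}$$
For $i\le j$ this follows from (4) and Lemma 2. For $i>j$, the function $h_{J,i}$ is a sum of mean-zero functions on cubes of $\mathcal D_i$ disjoint from $\hat J$. By (4) and (K1) for $K^*$,
$$|Th_{J,i}(x)|\lesssim4^{-i\delta}\int_{|x-y|\ge4^{-j}}|x-y|^{-d-\delta}|h_i(y)|\,d\sigma(y)\qquad(x\in J\cap X).$$
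Lemma 1(a) then gives (13).

Put $\Gamma_Jf=\Delta'_JT(E_{\hat J}f-f_{\hat J}1_{\hat J})$. By (12), (13), Young's convolution inequality and Proposition 3,
$$\sum_j\sum_{J\in\mathcal D_j'\ \rm good}\|\Delta'_JTE_{j-r}f-\Gamma_Jf\|^2\lesssim M^2\|f\|^2.\tag{14}$$

Apply (14) to $f=p1_Q$, where $p\in V$ and $Q\in\mathcal D$. If $\hat J\subset Q$, then $E_{j-r}f=f$. So polynomial testing yields
$$\sum_{\hat J\subset Q}\|\Gamma_J(p1_Q)\|^2\lesssim M^2\|p1_Q\|^2.$$
Since $1\in V$, we have $\Gamma_J=\Gamma_JE_{\hat J}$. Thus (11), applied to a multiple of the forms $\Lambda_I(h)=\sum_{\hat J=I}\|\Gamma_Jh\|^2$, gives $\sum_J\|\Gamma_Jf\|^2\lesssim M^2\|f\|^2$ for all $f$. Combine this with (14). ∎

**Completion of the proof.** Fix unit vectors $f\in L^2(\sigma)$ and $g\in L^2(\omega)$. Write $f=E_{-\infty}f+f_{\rm good}+f_{\rm bad}$, sorting the $\Delta_If$ by goodness of $I$. Decompose $g$ likewise. By independence of the grids,
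$$\mathbb E\|f_{\rm bad}\|+\mathbb E\|g_{\rm bad}\|\lesssim2^{-\gamma r/2}.$$

On every $Q\in\mathcal D$, the function $E_{-\infty}f$ agrees with an element of $V$. Testing on cubes that increase to $\mathbb R^n$ gives $\|TE_{-\infty}\|\le\mathfrak T_{\rm pol}$. The same holds for $T^*E'_{-\infty}$. Hence
$$|\langle Tf,g\rangle|\le2M+C2^{-\gamma r/2}\|T\|+\mathbb E|\langle Tf_{\rm good},g_{\rm good}\rangle|.\tag{15}$$

Expand the last pairing as $\sum_{i,j}\langle TD_if_{\rm good},D'_jg_{\rm good}\rangle$. Since $T$ is bounded, we may keep finitely many generations and pass to the limit. The part $i<j-r$ is $O(M)$ by Proposition 4 and Cauchy–Schwarz. The part $j<i-r$ is $O(M)$ by Proposition 4 for $T^*$.

Suppose $|i-j|\le r$. Put $u=D_if_{\rm good}$ and $v=D'_jg_{\rm good}$. Let $\Sigma_j$ be the $\varepsilon4^{-j}$-neighbourhood of $\partial'_{j+1}$, and let $u_0=u1_{\Sigma_j^c}$. For $J\in\mathcal D'_j$ let $J^*=\{y:\operatorname{dist}(y,J)<2\operatorname{diam}J\}$. Then
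$$\langle Tu_0,v\rangle=\sum_J\langle T(u_01_{(J^*)^c}),\Delta'_Jv\rangle+\sum_J\sum_{L\text{ child of }J}\Big[\langle u_01_L,T^*(v1_L)\rangle+\langle T(u_01_{J^*\setminus L}),v1_L\rangle\Big].$$
The three contributions are bounded as follows.

* The first is $\lesssim A\|u\|\|v\|$ by Lemma 2.
* The second is at most $\mathfrak T_{\rm pol}\|u\|\|v\|$, because $v1_L\in1_LV'$.
* The third involves only $\varepsilon4^{-j}\le|x-y|\lesssim4^{-j}$. It is $\lesssim\varepsilon^{-d}A\|u\|\|v\|$ by Lemma 1(a).

It remains to treat the strip. We have $|\langle T(u1_{\Sigma_j}),v\rangle|\le\|T\|\,\|1_{\Sigma_j}D_if\|\,\|D_j'g\|$. By (2) and independence, $\mathbb E\|1_{\Sigma_j}D_if\|^2\lesssim\varepsilon^{1/2}\mathbb E\|D_if\|^2$.

Summing over $|i-j|\le r$ by Cauchy–Schwarz and returning to (15), we obtain
$$\|T\|\le C_{r,\varepsilon}M+C\big(2^{-\gamma r/2}+r\varepsilon^{1/4}\big)\|T\|.$$
Choose $r$ large, then $\varepsilon$ small, and absorb the last term. ∎

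## 6. From polynomials to indicators

Let $\mathfrak T_{\rm gl}$ be the least constant such that
$$\|T1_Q\|\le\mathfrak T_{\rm gl}\,\sigma(Q)^{1/2},\qquad\|T^*1_Q\|\le\mathfrak T_{\rm gl}\,\omega(Q)^{1/2}\qquad(Q\in\mathcal Q).$$
The next result contains Theorem C.

**Proposition 5.** *Under the hypotheses of Theorem C, $\|T\|\lesssim\mathcal A+\mathfrak T$, where $\mathfrak T$ is either $\mathfrak T_1$ or $\mathfrak T_{\rm gl}$.*

*Proof.* By Theorem B, symmetry and absorption, it suffices to prove that
$$\|1_QT(p1_Q)\|\le\big(C_\varepsilon(\mathcal A+\mathfrak T)+C\varepsilon\|T\|\big)\|p1_Q\|\tag{16}$$
for $Q\in\mathcal Q$, $0\ne p\in V$ and $0<\varepsilon<1$.

Let $Z$ consist of the centre of $Q$ and the zeros of $p$. When $n=1$, use the real parts of the complex zeros. The hypothesis on $V$ ensures that $Z$ has boundedly many points. Put $\rho(y)=\operatorname{dist}(y,Z)$.

Take a Whitney partition of unity $\{\varphi_k\}$ on $\mathbb R^n\setminus Z$. Thus $\varphi_k$ is supported in $B_k=B(z_k,t_k)$ with $t_k=\rho(z_k)/10$, we have $|\nabla\varphi_k|\lesssim1/t_k$, and the balls $2B_k$ have bounded overlap. Factoring $p$ into linear factors shows that
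$$|p|\approx|p(z_k)|,\qquad|\nabla p|\lesssim|p(z_k)|/t_k\qquad\text{on }2B_k.\tag{17}$$

If $y\in B_k$ and $x\notin2B_k$, then $|x-y|\ge\rho(y)/11$. This inequality is trivial for $y\in Z$. Applying Lemma 1(c) at each point of $Z$ gives
$$\Big\|T(p1_Q)-\sum_k1_{2B_k}T(p\varphi_k1_Q)\Big\|\lesssim\mathcal A\|p1_Q\|.$$

Fix a ball $B=B_k$ that meets $Q$. Write $t=t_k$ and $u=p\varphi_k/p(z_k)$. Then $|u|\lesssim1$ and $|\nabla u|\lesssim1/t$. Also $4t\le\ell(Q)$, because $Z$ contains the centre of $Q$. By (17) and bounded overlap, (16) will follow from
$$\|1_{Q\cap2B}T(u1_Q)\|\le\big(C_\varepsilon(A+\mathfrak T)+C\varepsilon\|T\|\big)\sigma(Q\cap2B)^{1/2}.\tag{18}$$

Suppose $Q\cap B$ is covered by at most $C_\varepsilon$ disjoint cubes $L\subset Q$, each meeting $B$ and of diameter at most $\varepsilon t$. Put $u_0=\sum_Lu(c_L)1_L$, where $c_L$ is the centre of $L$. Then
$$|u_0|\lesssim1_{Q\cap2B},\qquad|u1_Q-u_0|\lesssim\varepsilon1_{Q\cap2B}.$$
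So we may replace $u1_Q$ by $u_0$ in (18).

If $\mathfrak T=\mathfrak T_{\rm gl}$, take the $L$ to be grid descendants of $Q$ of side comparable to $\varepsilon t$. The triangle inequality finishes the proof.

If $\mathfrak T=\mathfrak T_1$, fix a unit vector $g\in L^2(\omega)$ supported in $Q\cap2B$. Choose a cube $Q'\subset Q$ of side $4t$ containing $Q\cap2B$. Fix $\lceil n\varepsilon^{-2}\rceil$ distinct primes larger than $8/\varepsilon$. For each such prime $N$, cut $Q'$ into $N^n$ equal cubes.

The interior cutting hyperplanes for different primes are distinct. Let $\Sigma_N$ be the $\vartheta t$-neighbourhood of those belonging to $N$. For small $\vartheta=\vartheta(\varepsilon)$, the sets $\Sigma_N$ have overlap at most $n$. Hence some $N$ satisfies $\|g1_{\Sigma_N}\|\le\varepsilon$. Use that partition to define $u_0$. Then
$$\langle Tu_0,g\rangle=\langle Tu_0,g1_{\Sigma_N}\rangle+\sum_Lu(c_L)\Big[\langle T1_L,g1_{L\setminus\Sigma_N}\rangle+\langle T1_L,g1_{Q'\setminus(L\cup\Sigma_N)}\rangle\Big].$$
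The first term is $\lesssim\varepsilon\|T\|\sigma(Q\cap2B)^{1/2}$. The second is controlled by $\mathfrak T_1$. The third involves only $\vartheta t\le|x-y|\lesssim t$, so Lemma 1(a) applies. This proves (18). ∎

## 7. Proof of Theorem A

### Necessity

Since $P_\omega$ is the adjoint of $P_\sigma$, we have $\mathfrak T_{\rm box}\le\|P_\sigma\|$.

The bound for $\mathcal B$ is a known argument; compare [SZ]. Put $\phi(z)=(z-\lambda)/(1-\bar\lambda z)$. Write $(1-t)^d=\sum_k c_kt^k$, where $\sum_k|c_k|<\infty$. Then
$$\frac{(1-|\lambda|^2)^d}{(1-\bar\lambda z)^d(1-\lambda\bar w)^d}=\sum_kc_k\frac{\phi(z)^k\,\overline{\phi(w)}^{\,k}}{(1-z\bar w)^d}.$$
Since $|\phi|\le1$, the rank-one kernel on the left has norm $\lesssim\|P_\sigma\|$. Taking the supremum over $\lambda$ gives $\mathcal B\lesssim\|P_\sigma\|$.

### Sufficiency

**Lifting.** Let $X$ and $Y$ be the closed upper and lower half-planes. Lift $\omega$ and $\sigma$, restricted to $\mathbb D\setminus\{0\}$, to $2\pi$-periodic measures $\tilde\omega$ on $X$ and $\tilde\sigma$ on $Y$, through $z=e^{ix}$ and $w=e^{i\bar y}$. Neither lift charges the real axis. The kernel becomes
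$$K(x,y)=(1-e^{i(x-y)})^{-d}.$$
We have $|1-e^{i\zeta}|\approx|\zeta|$ for $|\zeta|\le6$. By Taylor's theorem, (K1) and (K2) hold for $K$ and $K^*$ at distances up to $4$. Here $\kappa=\lfloor d\rfloor+1$, the space $V'$ consists of the holomorphic polynomials of degree at most $\lfloor d\rfloor$, and $V=\overline{V'}$.

Proposition 5 therefore applies to $T_{a,1}$, $0<a<1$, with the measures $\tilde\sigma,\tilde\omega$. We estimate $\mathcal A$ and $\mathfrak T_{\rm gl}$.

**The Muckenhoupt constant.** For $m\in\mathbb R$ and $h>0$ we claim that
$$h^{2d}\int\frac{d\tilde\omega(x)}{(h+|x-m|)^{2d}}\int\frac{d\tilde\sigma(y)}{(h+|y-m|)^{2d}}\lesssim\mathcal B^2.\tag{19}$$

For $h\le1$ take $\lambda=e^{im-h}$, so that $1-|\lambda|^2\approx h$. Every lift $x$ of $z$ satisfies $|1-\bar\lambda z|\le h+|x-m|$. The lifts with $|\operatorname{Re}x-m|>\pi$ contribute $O(1)$ to $\sum_x(h+|x-m|)^{-2d}$. So this sum is $\lesssim|1-\bar\lambda z|^{-2d}$. The same holds for $w$, which proves (19) in this case.

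For $h>1$ the sums over lifts are $O(h^{1-2d})$. The left side of (19) is then $\lesssim h^{2-2d}\sigma(\mathbb D)\omega(\mathbb D)\le\mathcal B^2$.

Now let $B=B(c,t)$ meet $X$. Put $m=\operatorname{Re}c$ and $h=t+|\operatorname{Im}c|$. Then $B\subset B(m,h)$, and $h+|y-m|\le5|y-c|$ for $y\in Y\setminus2B$. By (19) and symmetry, $\mathcal A\lesssim\mathcal B$.

**The testing constant.** For $0<a\le1$ let $G_a$ be the operator with kernel $K(x,y)\psi(|x-y|/a)$. Then $T_{a,1}=G_1-G_a$. We show that
$$\|G_a1_Q\|\lesssim(\mathcal B+\mathfrak T_{\rm box})\,\tilde\sigma(Q)^{1/2}\qquad(Q\in\mathcal Q).\tag{20}$$
Note that $|x-y|\ge|\operatorname{Im}y|$ on $X\times Y$. Let $m_Q$ be the real part of the centre of $Q$.

If $Q$ lies above the axis, there is nothing to prove. If it lies below, (G) gives $|y-m_Q|\lesssim|x-y|$ for $y\in Q$, and Lemma 1(c) applies.

Otherwise the axis cuts $Q$ in its middle third. Let $\nu\ge4$ be the least integer with $t:=\ell(Q)/\nu\le a/3$. Then either $\nu=4$ or $t>a/4$. Divide $Q\cap\mathbb R$ into $\nu$ intervals $I$ of length $t$. Put $h=-\log(1-t/2\pi)$, so that $t/2\pi\le h\le t$. Define
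$$S_I=I\times[-h,0)\subset Q,\qquad S_I^*=I\times(0,h].$$
These are lifts of the Carleson box $C_I$.

On $U=\{y\in Q:\operatorname{Im}y<-h\}$ we have $|x-y|\gtrsim t$. If $\nu=4$, apply Lemma 1(c) at $m_Q$. If $t>a/4$, apply Lemma 1(a). In both cases $\|G_a1_U\|\lesssim\mathcal B\,\tilde\sigma(Q)^{1/2}$.

In both cases, also, the supports of the functions $G_a1_{S_I}$ have bounded overlap. It therefore suffices to prove (20) with $S_I$ in place of $Q$. There are three regions for $x$.

* If $x\in S_I^*$, then $|x-y|\le3t\le a$ for $y\in S_I$. So $G_a1_{S_I}(x)=P_\sigma1_{C_I}(e^{ix})$, and box testing applies.
* If $\operatorname{Re}x\notin I$, the endpoint $m$ of $I$ nearest to $x$ satisfies $|y-m|\le|x-y|$ for all $y\in S_I$.
* If $\operatorname{Im}x>h$, either endpoint $m$ satisfies $|y-m|\lesssim|x-y|$ for all $y\in S_I$.

Lemma 1(c) at the two endpoints handles the last two regions. This proves (20). The dual estimate is symmetric, so $\mathfrak T_{\rm gl}\lesssim\mathcal B+\mathfrak T_{\rm box}$. Proposition 5 now gives
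$$\sup_{0<a<1}\|T_{a,1}\|\lesssim\mathcal B+\mathfrak T_{\rm box}.$$

**Return to the disc.** Let $f$ be bounded and compactly supported in $\mathbb D$. Let $f_0$ be its lift, restricted to $|\operatorname{Re}y|\le3\pi$. Then $\|f_0\|\lesssim\|f\|$, and $f_0$ vanishes near the axis. So $T_{a,1}f_0=G_1f_0$ for small $a$.

The kernel $K$ is bounded where $|x-y|\ge1$ and $|\operatorname{Re}(x-y)|\le\pi$. Hence
$$|P_\sigma f(e^{ix})-G_1f_0(x)|\lesssim\|f\|_{L^1(\sigma)}\qquad(|\operatorname{Re}x|\le\pi).$$
This error also covers a possible atom of $\sigma$ at $0$. Moreover $|P_\sigma f(0)|\le\|f\|_{L^1(\sigma)}$. Since $\sigma(\mathbb D)\omega(\mathbb D)\le\mathcal B^2$, we conclude that
$$\|P_\sigma f\|_{L^2(\omega)}\lesssim(\mathcal B+\mathfrak T_{\rm box})\|f\|_{L^2(\sigma)}.$$
Such functions $f$ are dense in $L^2(\sigma)$, and Theorem A follows. ∎
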